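\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcounter{para}[subsection]
\renewcommand{\thepara}{\thesubsection.\arabic{para}}
\newcommand{\para}[1]{\par\medskip\refstepcounter{para}{\bf\thepara}\ --- {\bf #1}\ }

\def\CC{{\mathbb C}}\def\QQ{{\mathbb Q}}
\def\A{{\mathcal A}}\def\B{{\mathcal B}}\def\Hi{{\mathcal H}}
\def\Li{{\mathcal L}}\def\N{{\mathcal N}}\def\Oc{{\mathcal O}}
\def\Pc{{\mathcal P}}\def\Yc{{\mathcal Y}}
\def\lig{{\mathfrak g}}\def\lib{{\mathfrak b}}
\def\lin{{\mathfrak n}}\def\liu{{\mathfrak u}}
\def\Ad{{\rm Ad}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\square$\par\medskip}
\newenvironment{remark}{\par\medskip\noindent{\bf Remark.}}{\par}

\begin{document}
\title{Fulton's conjecture to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
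\maketitle

\begin{abstract}
Fulton's conjecture says that a stretched Littlewood-Richardson coefficient is constant once its first difference vanishes. We prove the corresponding statement for differences of every order and for every simple group, after an explicit dilation that is independent of the rank and of the weights. The proof bounds base loci on GIT quotients by means of the geometry of closed galleries.
\end{abstract}

\section{Introduction}

Let $G$ be a simple, simply connected complex group, and write $V_\lambda$ for its irreducible representation of highest weight $\lambda$. Fix dominant weights $\lambda_1,\dots,\lambda_s$ whose sum lies in the root lattice, and set
$$
m(N)=\dim\,(V_{N\lambda_1}\otimes\cdots\otimes V_{N\lambda_s})^G\qquad(N\geq 0).
$$
We assume throughout that $m(N)\neq0$ for some $N>0$. Let $k$ be the least common multiple of the coefficients of the highest root. It is $1$ in type $A$, $2$ in types $B,C,D$, $6$ for $G_2$ and $E_6$, $12$ for $F_4$ and $E_7$, and $60$ for $E_8$. The function $m$ is a quasi-polynomial of period $k$ (see Section~\ref{sec:quot}). We call $d$ its degree.

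For $G={\rm SL}_r$ and $s=3$, the $m(N)$ are the stretched Littlewood-Richardson coefficients $c_{N\lambda\,N\mu}^{N\nu}$, and Fulton's conjecture reads
$$
m(1)-m(0)=0\ \Rightarrow\ d=0.
$$
Knutson, Tao and Woodward \cite{KTW} established it, and Belkale \cite{Bel} and Ressayre \cite{Res} found geometric proofs. The implication $m(1)=2\Rightarrow d=1$, conjectured by King, Tollu and Toumazet, is a theorem of Ikenmeyer \cite{Ik}, reproved by Sherman \cite{Sh}. For Kostka numbers, Garber, Pak and Slonim \cite{GPS} show that finitely many functions $m$ have a given value $m(1)$. Outside type $A$ Fulton's implication fails. Belkale, Kumar and Ressayre \cite{BKR} obtained a substitute for certain weights coming from Schubert calculus.

This note treats all degrees and all groups, with no assumption on the size of the multiplicities. Consider the difference of order $j$ and step $q$,
$$
\Delta_j(q)=\sum_{i=0}^j(-1)^{j-i}\binom ji\,m(iq).
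$$

\begin{theo}\label{th:main}
Let $j\geq0$, and let $q$ be a multiple of $k$ with $q\geq(2j^2-j+1)k$. Then $\Delta_j(q)\geq0$, and
$$
\Delta_j(q)=0\iff d<j.
$$
Moreover, if $d\geq j$, the series $(1-t)^{j+1}\sum_{N\geq0}m(Nq)t^N$ has nonnegative coefficients. In particular $m(q)\geq j+1$ in that case.
\end{theo}

\begin{coro}\label{cor:persist}
Let $j\geq1$, and let $Q$ be a quasi-polynomial of period $k$ and degree less than $j$. If $m(N)=Q(N)$ for $0\leq N\leq j(2j^2-j+1)k$, then $m(N)=Q(N)$ for all $N\geq0$.
\end{coro}

For example, if $c_{N\lambda\,N\mu}^{N\nu}$ agrees with a quadratic polynomial for $0\le N\leq48$, it does so for all $N$, however long the partitions and however large the coefficients. For $j=0$, Theorem~\ref{th:main} says that $k$ is a saturation factor. This should be compared with the factor $k^2$ of Kapovich and Millson \cite{KM}, and with the factor $1$ in type $A$ \cite{KT} and for three weights in type $D$ \cite{OAI}.

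Belkale and Sherman argue by studying the base locus of the invariants. We do the same in arbitrary codimension. Let $R=\bigoplus R_N$ be the ring of invariants, so that $\dim R_N=m(N)$, and let $M={\rm Proj}\,R$.

\begin{theo}\label{th:base}
For $j$ and $q$ as in Theorem~\ref{th:main}, every component of the common zero locus of $R_q$ in $M$ has codimension greater than $j$.
\end{theo}

The proof rests on two facts:
\begin{enumerate}
\item $M$ is dominated by a quotient of a variety of closed galleries, and this quotient is log Calabi-Yau;
\item the open strata of this quotient are fibred by symplectic orbifolds in which complete subvarieties are isotropic.
\end{enumerate}
By the first, sections extend to $M$ from the image of any stratum. By the second, a subvariety of small codimension meets the image of a stratum of small dimension. The dimension of $M$ thus drops out of the estimates.

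We do not claim that our bound on $q$ is optimal. For $j=1$ in type $A$ it gives $q=2$, whereas Fulton's conjecture allows $q=1$. We have not been able to decide whether the equivalence in Theorem~\ref{th:main} holds with $q=k$ for all $j$.

Several ingredients have close precedents. The log Calabi-Yau structure on triples of flags in type $A$ is used by Magee \cite{Mag}. Our galleries are a cyclic version of Escobar's brick manifolds \cite{Esc}. The $2$-form is the one used by Boalch \cite{Boa} and Mellit \cite{Me}, and the isotropy argument is modelled on the semismallness of symplectic resolutions \cite{Kal}.

\section{Geometry of closed galleries}

We fix a Borel subgroup $B=TU$ of $G$, and write $\lib$ and $\lin$ for the Lie algebras of $B$ and $U$. We view $\B=G/B$ as the variety of Borel subgroups. The line bundle $\Li_\nu$ on $\B$ is normalized to be nef for $\nu$ dominant. The Killing form is written $(\ ,\ )$, so that $\lin^\perp=\lib$.

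\subsection{The quotient $M$}\label{sec:quot}

\para{Invariants.}\label{par:ring}
Let $X$ be the product of partial flag varieties, and $\Li$ the ample line bundle on it, such that $H^0(X,\Li^N)=\bigotimes_iV_{N\lambda_i}^*$. Then $R_N=H^0(X,\Li^N)^G$ and $M=X^{\rm ss}/\!/G$.

Since $H^i(X,\Li^N)=0$ for $i>0$ and $N\geq0$, the section ring of $\Li$ has rational singularities. By Boutot's theorem \cite{Bou}, so does $R$. Hence $R$ is a normal Cohen-Macaulay domain with negative $a$-invariant \cite{Wa}. It follows that $m$ is a quasi-polynomial on the whole range $N\geq0$, of degree $d=\dim M$. The same applies to $\bigoplus_NR_{Nq}$, which is the ring attached to the weights $q\lambda_i$.

\para{Descent.}
Statements of the following kind go back to \cite[Section~7]{KT}; see also \cite{Bu}.

\begin{lemma}\label{lem:descent}
The bundle $\Li^k$ descends to an ample line bundle $\Hi$ on $M$, and $H^0(M,\Hi^N)=R_{Nk}$.
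\end{lemma}

\begin{proof}
Let $x\in X^{\rm ss}$, and let $\theta$ be the character of the stabilizer $G_x$ on the fibre $\Li_x$. By Kempf's descent lemma \cite[Theorem~2.3]{DN}, it suffices to show that $\theta(t)^k=1$ for every semisimple $t\in G_x$. Some invariant section is nonzero at $x$, so $\theta$ has finite order. It is trivial on the centre $Z(G)$, because $\sum\lambda_i$ lies in the root lattice $\Lambda$.

The centralizer $H$ of $t$ is connected and reductive. A parabolic subgroup containing $t$ contains a maximal torus of $H$, hence contains $Z(H)$. So $Z(H)\subset G_x$, and $\theta$ is trivial on $Z(G)Z(H)^\circ$.

The group $Z(H)/Z(G)Z(H)^\circ$ is dual to the torsion of $\Lambda/\Lambda_H$, where $\Lambda_H$ is the root lattice of $H$. Up to conjugacy, $\Lambda_H$ is generated by a proper subset of the extended Dynkin diagram. The torsion is then cyclic, and its order is the gcd of the marks outside this subset. This order divides $k$. Since $t\in Z(H)$, we get $\theta(t)^k=1$.
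\end{proof}

For all large $N$, the ring $R$ is therefore finite over $\CC[R_{Nk}]$. The minimal period of $m$ divides all these $Nk$, so it divides $k$.

\para{Extending sections.}
We use the following known results from birational geometry.

\begin{theo}[Ambro, Fujino, Liu]\label{th:qlc}
Let $f:Y\to M$ be a surjective morphism with connected fibres between normal projective varieties. Let $(Y,D_Y)$ be log canonical with $K_Y+D_Y\sim0$. Let $W$ be either $M$ or the reduced image of a log canonical centre, and let $\Hi$ be an ample line bundle on $M$.
\begin{enumerate}
\item The restriction $H^0(M,\Hi^N)\to H^0(W,\Hi^N)$ is onto for $N\geq1$.
\item The bundle $\Hi^N|_W$ is globally generated for $N>\binom{\dim W+1}{2}$.
\end{enumerate}
\end{theo}

Here is how this follows from the sources. A log resolution of $(Y,D_Y)$ makes $M$ a quasi-log canonical pair with trivial quasi-log canonical class, and $W$ is one of its strata. By \cite[Theorem~4.4]{Am} or \cite[Theorem~6.3.5]{Fu}, $W$ is again such a pair, and $H^1(M,{\mathcal I}_W\otimes\Hi^N)=0$ for $N\geq1$. This gives the first assertion. The second is the Angehrn-Siu theorem for these pairs \cite{Liu}: an ample line bundle $\N$ on $W$ is globally generated if $\N^{\dim V}\cdot V>\binom{\dim W+1}{2}^{\dim V}$ for every subvariety $V$ of positive dimension.

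\subsection{A log Calabi-Yau model}

\para{Galleries.}
Adding zero weights does not change $R$, so we may take $s$ as large as we wish. Put $\ell=\dim\B$ and $n=s\ell$. Let $(\alpha_1,\dots,\alpha_n)$ be the sequence of simple roots obtained by repeating $s$ times a reduced word for the longest element of the Weyl group.

A {\it gallery} is a sequence $(B_0,\dots,B_n)\in\B^{n+1}$ in which $B_{l-1}$ and $B_l$ lie in a common minimal parabolic subgroup of type $\alpha_l$, for every $l$. Galleries form a tower $\widetilde Z$ of ${\mathbb P}^1$-bundles over $\B$. The divisors $D_l=\{B_{l-1}=B_l\}$ have simple normal crossings. We put $D=\sum D_l$.

Let $Z\subset\widetilde Z$ be the locus of {\it closed} galleries, defined by $B_n=B_0$. We view it inside $\B^n$. Consider
$$
\pi:\B^n\to\B^s,\qquad(B_1,\dots,B_n)\mapsto(B_\ell,B_{2\ell},\dots,B_{s\ell}).
$$
Its restriction to $Z$ is an isomorphism over the dense open set where cyclically consecutive Borel subgroups are opposite. We keep the notation $\Li$ for the pullback of $\Li$ under $\B^n\to\B^s\to X$.

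\begin{lemma}\label{lem:A}
For $s$ large, there is an ample line bundle $\A$ on $\B^n$ such that:
\begin{enumerate}
\item every $\A$-semistable point is stable, and so has finite stabilizer;
\item every $\A$-stable point maps to $X^{\rm ss}$;
\item the closed gallery over a general point of $\B^s$ is $\A$-stable.
\end{enumerate}
\end{lemma}

\begin{proof}
On a product of flag varieties, the Hilbert-Mumford criterion need only be tested on maximal parabolic subgroups $P$, each with its fundamental coweight. The weight $\mu^{\N}(z,P)$ is linear in $\N\in{\rm Pic}(\B^n)_\QQ$. As $z$ and $P$ vary, we obtain a finite set $\Phi$ of nonzero linear forms.

The weight of $\Li_\rho$ is positive on the open $P$-orbit of $\B$. So there is $c>0$, independent of $s$, with the following property: a point of $\B^s$ that is not stable for $\N_0=\Li_\rho^{\boxtimes s}$ has at least $cs$ coordinates outside the open orbit of some $P$. These points have codimension at least $cs-\ell$. For $s$ large, we may therefore choose $z_0\in Z$ over a general point of $\B^s$ that is $\N_0$-stable and maps to $X^{\rm ss}$.

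For $\varepsilon>0$, the class $\Li+\varepsilon\pi^*\N_0$ is nef, and all its weights at $z_0$ are positive. Take $\varepsilon$ small, and a general ample rational class $\A$ close to this one. The weights of $\A$ at $z_0$ are positive, no form in $\Phi$ vanishes on $\A$, and every form in $\Phi$ that is negative on $\Li$ is negative on $\A$. A multiple of $\A$ has the three properties.
\end{proof}

From now on, stable means $\A$-stable.

\para{Coordinates.}\label{par:coord}
Fix $I\subset\{1,\dots,n\}$, and consider the galleries that lie on $D_l$ exactly for $l\in I$. We delete repeated terms and renumber. Let $\beta_1,\dots,\beta_p$ be the remaining simple roots, with root vectors $E_l$ and lifts $\dot s_l\in G$ of their reflections. For $z\in\CC^p$, put
$$
g_0=1,\qquad g_l=g_{l-1}\exp(z_lE_l)\,\dot s_l,\qquad F(z)=g_p .
$$
The map $z\mapsto(g_lB)_l$ is an isomorphism from $\CC^p$ onto the variety of such galleries that start at $B$. The gallery is closed if and only if $F(z)\in B$.

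Set $\lib_l=\Ad(g_l)\lib$, $\lin_l=\Ad(g_l)\lin$ and $e_l=\Ad(g_{l-1})E_l$. Then
\begin{equation}\label{eq:coord}
dg_l\,g_l^{-1}=\sum_{i\leq l}e_i\,dz_i,\qquad
\lin_{l-1}=\liu_l\oplus\CC e_l,\quad\mbox{where }\liu_l=\lin_{l-1}\cap\lin_l .
\end{equation}

\begin{lemma}\label{lem:subm}
If the gallery of $z$ is closed and stable, then the map $\CC^p\to G/U$ induced by $F$ is a submersion at $z$.
\end{lemma}

\begin{proof}
The stabilizer is finite, so $\bigcap\lib_l=0$. Taking orthogonals gives $\sum\lin_l=\lig$. By \eqref{eq:coord}, $\lin_{l-1}\subset\lin_l+\CC e_l$, and $\lin_p=\lin$. Hence the $e_l$ span $\lig/\lin$, which is the claim.
\end{proof}

\para{Strata.}
Take a stable closed gallery, and let $I$ be the set of $l$ such that it lies on $D_l$. By Lemma~\ref{lem:subm}, the map $(B_0,B_n):\bigcap_{l\in I}D_l\to\B^2$ is a submersion at this point. So the stable locus of $Z$ is smooth, and $D$ cuts a simple normal crossing divisor on it.

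Let $Z^0$ be the connected component of this locus that contains the galleries of Lemma~\ref{lem:A}(3). It is birational to $\B^s$. The geometric quotient $Y=Z^0/G$ is a normal projective variety, and Lemma~\ref{lem:A}(2) gives a surjective morphism $f:Y\to M$.

A {\it stratum} is a connected component $S$ of $Z^0\cap\bigcap_{l\in I}D_l$, where $I$ may be empty. We write $S^\circ=S\setminus\bigcup_{l\notin I}D_l$.

\begin{prop}\label{prop:cy}
The fibres of $f$ are connected. There is a divisor $D_Y\geq0$ such that $(Y,D_Y)$ is log canonical and $K_Y+D_Y\sim0$. For every stratum $S\neq Z^0$, the variety $S/G$ is a log canonical centre.
\end{prop}

\begin{proof}
Let $M_1\subset M$ be affine and open. A rational function on $\B^s$ that is integral over $\Oc(M_1)$ is regular over $M_1$. It is invariant because $G$ is connected, so it belongs to $\Oc(M_1)$. Thus $\CC(M)$ is algebraically closed in $\CC(\B^s)\supset\CC(Y)$. Since $M$ is normal, $f$ has connected fibres.

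Write $\nu^{(l)}$ for the class of the pullback of $\Li_\nu$ under $B_l:\widetilde Z\to\B$. The relative canonical class of the $l$-th step of the tower is $-\alpha_l^{(l)}$. We also have $D_l=\rho^{(l-1)}+(\alpha_l-\rho)^{(l)}$. Indeed, on the variety of pairs $(B_{l-1},B_l)$, both sides have degree one on the fibres of the first projection, and both restrict to $\Li_{\alpha_l}$ on the diagonal. Summing over $l$,
$$
K_{\widetilde Z}+D=-2\rho^{(0)}+\sum_l\bigl(\rho^{(l-1)}-\rho^{(l)}\bigr)=-\rho^{(0)}-\rho^{(n)} .
$$
This identity is equivariant, because $G$ is semisimple. The normal bundle of $Z^0$ is the pullback of the tangent bundle of $\B$, so its determinant is $2\rho^{(0)}$. By adjunction, $\omega_{Z^0}(D)$ has an invariant generator. Contracting it with a basis of $\lig$ gives a rational top form $\eta$ on $Y$. Put $D_Y=-{\rm div}(\eta)$.

By Luna's slice theorem, $Y$ is \'etale locally $V/\Gamma$, where $V\subset Z^0$ is a smooth slice and $\Gamma$ is finite. The divisor $D|_V$ has simple normal crossings, and $\eta$ pulls back to a generator of $\omega_V(D|_V)$. The Hurwitz formula shows that the coefficients of $D_Y$ are $0$ or $1$. Under a finite crepant cover, log canonicity is preserved and log canonical centres map onto log canonical centres \cite[2.41--2.43]{Ko}. Applying this to $(V,D|_V)$ finishes the proof.
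\end{proof}

\subsection{Complete subvarieties of the open strata}

\para{A dimension bound.}
The next proposition is the main point of the argument.

\begin{prop}\label{prop:half}
Let $S$ be a stratum, and put $\delta=\dim S/G$. Let $C\subset S^\circ/G$ be a complete irreducible subvariety. Then $C$ is a point or $2\dim C\leq\delta-1$.
\end{prop}

\begin{proof}
We use the coordinates of Paragraph~\ref{par:coord}. We have $S^\circ=G\times_BA$, where $A$ is a $B$-stable open subset of $F^{-1}(B)$.

\smallskip
{\it Step 1: fixing the holonomy.} Let $h:A\to T$ be the torus part of $F$. It is a smooth map by Lemma~\ref{lem:subm}. Let $w$ be the product of the reflections of $\beta_1,\dots,\beta_p$.

Let $b\in B$ have torus part $t$. Moving $b$ to the right through a factor $\exp(z_lE_l)\dot s_l$ applies the corresponding reflection to its torus part. Hence $bF(z)=F(b\cdot z)\,b'$, where $b'\in B$ has torus part $w^{-1}(t)$. Therefore
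\begin{equation}\label{eq:hol}
h(b\cdot z)=\varphi(t)\,h(z),\qquad\mbox{where }\varphi(t)=t\,w^{-1}(t)^{-1}.
\end{equation}
So $h$ induces a morphism $S^\circ/G\to T/\varphi(T)$. Its target is affine, so it is constant on $C$. Let $\tau\in T$ represent this constant. Put
$$
A_\tau=h^{-1}(\tau),\qquad T'=(\ker\varphi)^\circ,\qquad r=\dim T',\qquad B'=T'U .
$$
Then $\Yc=[A_\tau/B']$ is a smooth Deligne-Mumford stack of dimension $\delta-r$. By \eqref{eq:hol}, it is finite over the closed substack of $[A/B]$ where $h\in\tau\varphi(T)$. Hence $\Yc\to S^\circ/G$ is proper with finite fibres, and its image contains $C$.

By Chow's lemma for Deligne-Mumford stacks and resolution of singularities, there is a smooth projective variety $\widetilde C$ with a morphism to $\Yc$ that induces a generically finite surjection $\widetilde C\to C$. This morphism is a principal $B'$-bundle $\Pc\to\widetilde C$ together with an equivariant map $\Pc\to A_\tau$.

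The space $\Pc$ is homotopy equivalent to the $T'$-bundle $\Pc/U$. By the Leray spectral sequence, the kernel of
\begin{equation}\label{eq:H2}
H^2(\widetilde C,\CC)\longrightarrow H^2(\Pc,\CC)
\end{equation}
is spanned by the Chern classes of $r$ line bundles. In particular, it consists of classes of type $(1,1)$.

\smallskip
{\it Step 2: the case $r=0$.} A power of $\A$ descends to an ample line bundle on $Y$. Its pullback to $\Pc$ is trivial, because $\Pc\to\B^n$ factors through $\CC^p$. If $r=0$, the map \eqref{eq:H2} is injective. The pullback of this ample bundle to $\widetilde C$ is then numerically trivial, so $C$ is a point.

It now suffices to prove that $2\dim C\leq\delta-r$.

\smallskip
{\it Step 3: a $2$-form with real periods.} On $\CC^p$, put
$$
\omega=\sum_{i<l}(e_i,e_l)\,dz_i\wedge dz_l .
$$
Let $\chi$ be the bi-invariant holomorphic $3$-form on $G$ given by $\chi(x,y,y')=(x,[y,y'])$. By \eqref{eq:coord}, $\partial e_l/\partial z_i$ equals $[e_i,e_l]$ for $i<l$, and vanishes otherwise. For $a<i<l$, the invariance of the Killing form gives
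$$
d\omega(\partial_a,\partial_i,\partial_l)
=\partial_a(e_i,e_l)-\partial_i(e_a,e_l)+\partial_l(e_a,e_i)
=-(e_a,[e_i,e_l]).
$$
Thus $d\omega=-F^*\chi$. We have $F(A_\tau)\subset\tau U$, and $\chi$ vanishes on $\tau U$. So the restriction of $\omega$ to $A_\tau$ is closed.

Let $\sigma$ be an integral $2$-cycle in $A_\tau$. Both $\CC^p$ and $\tau U$ are contractible. Hence $\sigma=\partial\gamma$ in $\CC^p$, and $F_*\sigma=\partial\gamma'$ in $\tau U$. By Stokes' formula,
$$
\int_\sigma\omega=-\int_{F_*\gamma-\gamma'}\chi .
$$
The right side is a period of the closed form $\chi$. It is real, because $G$ retracts onto a maximal compact subgroup, on which $\chi$ is real.

\smallskip
{\it Step 4: the kernel of $\omega$.} For a tangent vector $c\in\CC^p$ at $z\in A_\tau$, put $\xi_l=\sum_{i\leq l}c_ie_i$. The vector $c$ is tangent to $A_\tau$ exactly when $\xi_p\in\lin$. For two such vectors $c,c'$, we have $(\xi_p,\xi'_p)=0$. Since $(e_l,e_l)=0$, this gives
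$$
\omega(c,c')=2\sum_lc'_l\,(\xi_{l-1},e_l).
$$
So $c$ lies in the kernel of $\omega|_{A_\tau}$ if and only if there is $y\in\lin^\perp=\lib$ with
\begin{equation}\label{eq:ker}
(\xi_{l-1}-y,e_l)=0\qquad\mbox{for all }l.
\end{equation}
We claim that \eqref{eq:ker} holds if and only if $\xi_l-y\in\lib_l$ for all $l$. The condition is sufficient, because $e_l\in\lin_{l-1}$. For the converse we use descending induction. First, $\xi_p-y\in\lib=\lib_p$. If $\xi_l-y\in\lib_l$, then $\xi_{l-1}-y=\xi_l-y-c_le_l$ is orthogonal to $\liu_l$. By \eqref{eq:ker} it is also orthogonal to $e_l$. It is thus orthogonal to $\lin_{l-1}$, and so lies in $\lib_{l-1}$.

The vector $c$ moves the point $g_lB$ by $\xi_l$ modulo $\lib_l$. The claim therefore says that $c$ is in the kernel exactly when $c=y\cdot z$ for some $y\in\lib$. By \eqref{eq:hol}, $y\cdot z$ is tangent to $A_\tau$ exactly when $y\in{\rm Lie}(B')$. So the kernel of $\omega|_{A_\tau}$ is the tangent space of the $B'$-orbit. Since $\omega|_{A_\tau}$ is closed and $B'$ is connected, this form descends to a symplectic form on $\Yc$.

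\smallskip
{\it Step 5: isotropy.} Let $\omega_C$ be the pullback of this symplectic form to $\widetilde C$. It is a holomorphic $2$-form. By Step~3, its pullback to $\Pc$ has real periods. So the class of $\omega_C-\overline{\omega}_C$ lies in the kernel of \eqref{eq:H2}, and has type $(1,1)$. The Hodge decomposition forces $\omega_C=0$.

At a general point, $\widetilde C\to\Yc$ is an immersion, and we have just shown that it is isotropic. Hence $2\dim C\leq\dim\Yc=\delta-r$.
\end{proof}

\para{Meeting small strata.}
We now return to $M$.

\begin{coro}\label{cor:meet}
Let $E\subset M$ be closed and irreducible, of codimension at most $j$. Then $E$ meets $f(S/G)$ for some stratum $S$ with $\dim S/G\leq\max(j,2j-1)$.
\end{coro}

\begin{proof}
Since $f$ is surjective, $f^{-1}(E)$ has an irreducible component of codimension at most $j$ in $Y$. Let $E'$ be its preimage in $Z^0$. Choose a point of $E'$ that lies on as many $D_l$ as possible, and let $S$ be the smallest stratum through it. Then $E'\cap S\subset S^\circ$.

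Since $Z^0$ is smooth, $E'\cap S$ has codimension at most $j$ in $S$. It is closed and $G$-stable. Its image in $Y$ therefore contains a complete irreducible subvariety $C\subset S^\circ/G$ with $\dim C\geq\delta-j$, where $\delta=\dim S/G$. If $C$ is a point, then $\delta\leq j$. Otherwise Proposition~\ref{prop:half} gives $2(\delta-j)\leq\delta-1$, that is, $\delta\leq2j-1$.
\end{proof}

\section{Proof of the theorems}

We begin with Theorem~\ref{th:base}. Write $q=Nk$, so that $N>j(2j-1)$. Let $E\subset M$ be closed and irreducible, of codimension at most $j$. By Corollary~\ref{cor:meet}, $E$ contains a point $x$ of some $W=f(S/G)$ with $\dim W\leq\max(j,2j-1)$. Thus
$$
\binom{\dim W+1}{2}\leq j(2j-1)<N .
$$
By Lemma~\ref{lem:descent} and Proposition~\ref{prop:cy}, Theorem~\ref{th:qlc} applies to $W$. It gives a section of $\Hi^N|_W$ that is nonzero at $x$, and this section extends to an element of $H^0(M,\Hi^N)=R_q$. So $E$ is not contained in the zero locus of $R_q$. This proves Theorem~\ref{th:base}.

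\medskip
We turn to Theorem~\ref{th:main}. The function $i\mapsto m(iq)$ is a polynomial of degree $d$ for $i\geq0$. If $d<j$, it follows that $\Delta_j(q)=0$.

Assume now that $d\geq j$. By Paragraph~\ref{par:ring}, the ring $R'=\bigoplus_iR_{iq}$ is a Cohen-Macaulay domain of dimension $d+1\geq j+1$. By Theorem~\ref{th:base}, the ideal generated by $R_q$ has height at least $j+1$. So $j+1$ general elements of $R_q$ form a regular sequence in $R'$. Let $\sum b_it^i$ be the Hilbert series of the quotient by this sequence. Then $b_0=1$, all the $b_i$ are nonnegative, and
$$
(1-t)^{j+1}\sum_{i\geq0}m(iq)\,t^i=\sum_{i\geq0}b_it^i .
$$
The coefficient of $t$ gives $m(q)=j+1+b_1\geq j+1$. Dividing by $1-t$ and taking the coefficient of $t^j$ gives
$$
\Delta_j(q)=b_0+\cdots+b_j\geq1 .
$$
This proves Theorem~\ref{th:main}.

\medskip
Finally, in the situation of Corollary~\ref{cor:persist}, take $q=(2j^2-j+1)k$. The hypothesis gives $\Delta_j(q)=0$, so $d<j$. On each residue class modulo $k$, the functions $m$ and $Q$ are then polynomials of degree less than $j$ that agree at $j$ or more points. Hence $m=Q$.\hfill$\square$

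\begin{remark}
Some dilation is needed outside type $A$, already for $j=1$. In type $D$ or $E$, take three copies of the adjoint representation, so that $m(1)=1$. The functions $([x,y],z)^2$ and $(x,y)(y,z)(z,x)$ of three minimal nilpotent elements are nonzero elements of $R_2$. On three root vectors whose roots add up to zero, the second vanishes and the first does not. So $m(2)\geq2$ and $d\geq1$, although $\Delta_1(1)=0$.
\end{remark}

\begin{thebibliography}{KTW}

\bibitem[Am]{Am} F.~Ambro, {\it Quasi-log varieties}, Proc. Steklov Inst. Math. 240 (2003).

\bibitem[Bel]{Bel} P.~Belkale, {\it Geometric proof of a conjecture of Fulton}, Adv. Math. 216 (2007).

\bibitem[BKR]{BKR} P.~Belkale, S.~Kumar, N.~Ressayre, {\it A generalization of Fulton's conjecture for arbitrary groups}, Math. Ann. 354 (2012).

\bibitem[Boa]{Boa} P.~Boalch, {\it Quasi-Hamiltonian geometry of meromorphic connections}, Duke Math. J. 139 (2007).

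\bibitem[Bou]{Bou} J.-F.~Boutot, {\it Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. 88 (1987).

\bibitem[Bu]{Bu} N.~Bushek, {\it Some conditions for descent of line bundles to GIT quotients $(G/B\times G/B\times G/B)/\!/G$}, arXiv:1611.09818.

\bibitem[DN]{DN} J.-M.~Drezet, M.~S.~Narasimhan, {\it Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques}, Invent. Math. 97 (1989).

\bibitem[Es]{Esc} L.~Escobar, {\it Brick manifolds and toric varieties of brick polytopes}, Electron. J. Combin. 23 (2016).

\bibitem[Fu]{Fu} O.~Fujino, {\it Foundations of the minimal model program}, MSJ Memoirs 35, 2017.

\bibitem[GPS]{GPS} A.~Garber, I.~Pak, Z.~Slonim, {\it On stretched Kostka polynomials}, arXiv:2611.18973.

\bibitem[Ik]{Ik} C.~Ikenmeyer, {\it Small Littlewood-Richardson coefficients}, J. Algebraic Combin. 44 (2016).

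\bibitem[Ka]{Kal} D.~Kaledin, {\it Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem[KM]{KM} M.~Kapovich, J.~Millson, {\it A path model for geodesics in Euclidean buildings and its applications to representation theory}, Groups Geom. Dyn. 2 (2008).

\bibitem[KT]{KT} A.~Knutson, T.~Tao, {\it The honeycomb model of ${\rm GL}_n(\CC)$ tensor products I}, J. Amer. Math. Soc. 12 (1999).

\bibitem[KTW]{KTW} A.~Knutson, T.~Tao, C.~Woodward, {\it The honeycomb model of ${\rm GL}_n(\CC)$ tensor products II}, J. Amer. Math. Soc. 17 (2004).

\bibitem[Ko]{Ko} J.~Koll\'ar, {\it Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.

\bibitem[Liu]{Liu} H.~Liu, {\it The Angehrn-Siu type effective freeness for quasi-log canonical pairs}, Kyoto J. Math. 59 (2019).

\bibitem[Ma]{Mag} T.~Magee, {\it Littlewood-Richardson coefficients via mirror symmetry for cluster varieties}, arXiv:1709.05776.

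\bibitem[Me]{Me} A.~Mellit, {\it Cell decompositions of character varieties}, arXiv:1905.10685.

\bibitem[OAI]{OAI} OpenAI, {\it Tensor saturation for even spin groups}, preprint (2026), github.com/openai/math.

\bibitem[Re]{Res} N.~Ressayre, {\it A short geometric proof of a conjecture of Fulton}, Enseign. Math. 57 (2011).

\bibitem[Sh]{Sh} C.~Sherman, {\it Geometric proof of a conjecture of King, Tollu, and Toumazet}, arXiv:1505.06551.

\bibitem[Wa]{Wa} K.-i.~Watanabe, {\it Rational singularities with $k^*$-action}, in Commutative algebra (Trento, 1981), Dekker, 1983.

\end{thebibliography}

\end{document}
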